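\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
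\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\erfc}{erfc}

\title{On crystallization and orbital stability for point ions\\
in the fermionic Schr\"odinger--Poisson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fermionic Schr\"odinger--Poisson (reduced Hartree--Fock) model of hydrogen at zero temperature and at a high but fixed density. The ions are classical point charges whose positions are not prescribed.

We prove that i) in the plane, the triangular crystal is the only ground state among periodic states of all periods, and the energy excess bounds the strain and the defects; ii) in three dimensions, the face-centred cubic crystal is a strict local minimizer modulo translations. Both estimates are uniform in the size of the crystal, and both give orbital stability for solutions whose energy does not increase. No Jellium condition is imposed. Part i) uses the recently constructed sharp Fourier minorants for the triangular lattice; part ii) is independent of them.
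\end{abstract}

\section{Introduction}

The theory of stability of matter, founded by Dyson and Lenard \cite{DL} and surveyed in \cite{LS}, shows that the energy of a Coulomb system is proportional to the number of particles. It does not say how the particles are arranged. Catto, Le Bris and Lions \cite{CBL} constructed the periodic ground state of the electrons in mean-field models, with the ions clamped to a lattice. Whether free ions prefer a lattice to every other arrangement is the crystal problem; see \cite{BL,Simon}.

Komech and Kopylova \cite{KK} proved the orbital stability of finite crystals with moving ions. They assume the Jellium condition: the Fourier transform of the ion charge density vanishes at all nonzero reciprocal lattice vectors. Ions and electrons can then neutralize each other at every point, and each term of the energy is minimal separately. Point ions violate this condition at every such vector. Moreover, the estimates of \cite{KK} depend on the size of the crystal.

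Here we treat point ions at high density. We solve the crystal problem for this model in the plane, and we prove the local stability of a crystal in three dimensions.
\medskip

Let $\La\subset\R^d$ be the triangular lattice if $d=2$ and the face-centred cubic (fcc) lattice if $d=3$, with a cell of volume one. Let $\ell$ be its minimal distance. A \emph{motion} is an orientation-preserving isometry if $d=2$, and a translation if $d=3$. A \emph{perfect crystal} is the image of $\La$ under a motion.

Let $\Ga$ be any lattice such that $\T=\R^d/\Ga$ has integer volume $n$. A \emph{state} is a pair $(X,\ga)$. Here $X\subset\R^d$ is a $\Ga$-periodic set of ions with $n$ points per cell and counting measure $\nu_X$. The electronic density matrix $\ga$ is an operator on $L^2(\R^d)$ which commutes with the translations of $\Ga$ and satisfies
\[
0\le\ga\le1,\qquad 2\Tr\ga=n,\qquad \Tr(-\Delta\ga)<\infty .
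\]
The symbol $\Tr$ denotes the trace per cell of $\Ga$. The factor $2$ accounts for spin, and the electron density is $\rho_\ga(x)=2\ga(x,x)$.

Let $G=(-\Delta)^{-1}$ act on the nonzero Fourier modes of $\T$. Denote its kernel by $G_\Ga$, the fundamental solution of $-\Delta$ in $\R^d$ by $G_\infty$, and the scalar product of $L^2(\T)$ by $(\cdot,\cdot)$. The energy per cell is
\begin{align}
E(X,\ga)&=2\Tr(-\Delta\ga)+\la\Big[W(X)-(\nu_X,G\rho_\ga)+\frac12(\rho_\ga,G\rho_\ga)\Big],\label{E}\\
W(X)&=\frac12\sum_{i\ne j}G_\Ga(x_i-x_j)+\frac n2\lim_{x\to0}(G_\Ga-G_\infty)(x),\nonumber
\end{align}
where $x_1,\dots,x_n$ are the ions of one cell. Lengths are measured in units of the mean spacing $a$ of the ions. Then $\la$ is proportional to $a^{4-d}$, so small $\la$ means high density. Up to units, \eqref{E} is the energy of \cite{KK} written through the one-particle density matrix, with spin and with point ions.

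For $X=\Ga=\La$ and small $\la$ the energy has a unique minimizer $\ga_\la$. We denote its energy by $e_\la$.

To measure the disorder of planar ions, put $\jb{x}=(1+|x|^2)^{1/2}$, $\varrho_X=\min(1,\dist(\cdot,X))$ and
\begin{equation}\label{de}
\de_X(z)=\min_{\La'}\ \sup_{y}\frac{|\varrho_X(y)-\varrho_{\La'}(y)|}{\jb{y-z}^5},\qquad
\cD(X)=\int_\T\de_X^2(z)\,dz ,
\end{equation}
where $\La'$ runs over the perfect crystals. Thus $\de_X$ bounds the local strain, and it is of order one near any defect.

In \eqref{H} we attach to $X$ a screened Schr\"odinger operator $H_X$. For a perfect crystal it is the self-consistent Hamiltonian, with Fermi level $\mu$. The excitation of the electrons is measured by
\[
\cK(X,\ga)=\Tr\big[(H_X-\mu)(\ga-\ga_X)\big]\ \ge\ \Tr\big[|H_X-\mu|(\ga-\ga_X)^2\big],\qquad \ga_X=\one(H_X<\mu).
\]

The main results are the next two theorems. The constants $\la_0,c,\ve_*>0$ in them are absolute.

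\begin{theorem}[Crystallization]\label{t2}
Let $d=2$ and $0<\la\le\la_0$. For every $\Ga$ and every state,
\[
E(X,\ga)-ne_\la\ \ge\ c\la\,\cD(X)+\cK(X,\ga).
\]
In particular, the least energy per ion is $e_\la$, and it is attained only by the images of $(\La,\ga_\la)$ under motions.
\end{theorem}

For $d=3$ let $\Ga\subset\La$ and $X=\{m+u(m):m\in\La\}$, with a $\Ga$-periodic displacement $u$. Put $Du(b)=u(m')-u(m)$ for each pair $b=(m,m')$ of nearest neighbours, and $\|Du\|^2=\sum_{b\bmod\Ga}|Du(b)|^2$.

\begin{theorem}[Stability of the fcc crystal]\label{t3}
Let $d=3$ and $0<\la\le\la_0$. For every $\Ga\subset\La$ and every state with $\max_b|Du(b)|\le\ve_*$,
\[
E(X,\ga)-ne_\la\ \ge\ c\la\,\|Du\|^2+\cK(X,\ga).
\]
\end{theorem}

For ions of mass $M_0$, the Schr\"odinger--Poisson--Newton equations are
\begin{equation}\label{SPN}
i\dot\ga=[-\Delta-\la G(\nu_X-\rho_\ga),\ga],\qquad M_0\ddot x_j=-\partial_{x_j}E .
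\end{equation}
They formally conserve $E+E_{\rm kin}$, where $E_{\rm kin}=\frac12M_0\sum_j|\dot x_j|^2$.

\begin{cor}[Orbital stability]\label{cst}
Consider a $\Ga$-periodic solution of \eqref{SPN}, with continuous ion trajectories, whose total energy never exceeds $ne_\la+\ve$. If $d=2$, then at all times
\[
E_{\rm kin}+c\la\,\cD(X)+\cK(X,\ga)\le\ve .
\]
If $d=3$, the same holds with $\|Du\|^2$ in place of $\cD(X)$, provided that $\ve<c\la\ve_*^2$ and that initially $\max|Du|<\ve_*$.
\end{cor}

In a \emph{finite crystal}, as in \cite{KK}, the operator $\ga$ acts on $L^2(\T)$ instead of $L^2(\R^d)$.

\begin{cor}[Finite crystals]\label{cfin}
Let $d=2$, $\Ga=j\La$ and $n=j^2$. The least energy of the finite crystal, over all $X$ and $\ga$, is $ne_\la+O(1)$. Every minimizer satisfies $\cD(X)\le C/\la$, with $C$ independent of $j$.
\end{cor}

Thus the total amount of defects and strain stays bounded as the number of ions tends to infinity.
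\medskip

We now describe the method. To leading order the electrons form a uniform background, and the ions have the jellium energy $\la W(X)$. The response of the electrons is of order $\la^2n$. Such a bound can only show that the density of defects tends to zero with $\la$. For exact crystallization we must bound the \emph{change} of the response by $\la^2$ times the amount of disorder. Two facts make this hard. The crystal is a metal, so there is no gap to make the electronic energy short-ranged. Also, the Fermi surface is anisotropic and turns with the local orientation of the ions.

We first remove the long range of the Coulomb force by duality. Next we replace $H_X$ by an operator which is a Fourier multiplier on every perfect crystal. Its kernel feels the strain and the orientation, but not the displacement itself. We then cut the plane into only $O(\la^2\cD)$ discs and annuli, on each of which the orientation is constant up to a controlled error. Each piece costs $O(1)$, and in each piece we use a Lieb--Thirring inequality relative to the Fermi sea. The remaining terms are linear in the strain, and they cancel because the total area is fixed.

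\begin{remarks}
i) Theorem \ref{t2} uses one recent external result, Theorem \ref{tOA} below. It is proved in the preprints \cite{OA1,OA2} with computer assistance, and their repository reports a Lean formalization of the statement. We use only that statement. Theorem \ref{t3} does not depend on it.

ii) For $d=3$ we make no global claim. The global minimizer at high density is expected to be body-centred cubic, and this is open even for jellium.

iii) Corollary \ref{cst} is an a priori estimate. We do not study the Cauchy problem for \eqref{SPN}.

iv) The spin and the unit charge of the ions are used to place the Fermi sphere strictly inside the Brillouin zone; see \eqref{in}.
\end{remarks}

We turn to related work.
\smallskip

Periodicity of the optimal ions was proved by Blanc and Le Bris \cite{BLB} for one-dimensional models of Thomas--Fermi type, and by Kennedy and Lieb \cite{KL} for electrons and ions on a prescribed lattice. We know of no earlier proof for a continuum model of point ions and quantum electrons in dimension $d\ge2$.
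\smallskip

The results of Komech and Kopylova under the Jellium condition are collected in \cite{KKb}. E and Lu \cite{EL} derived elasticity from Kohn--Sham theory under stability hypotheses on the crystal.
\smallskip

For classical particles, Theil \cite{Th} proved planar crystallization for a class of pair potentials. Our Lemma \ref{lnull} adapts his resummation over nearest-neighbour bonds. Triangular minimality for jellium follows from \cite{OA1} by the heat kernel argument of Petrache and Serfaty \cite{PS}. Muratov and Simon \cite{MS} announced another proof, with rigidity estimates. Strict sign properties of the minorants of \cite{OA1,OA2} are studied in \cite{FP}. We need rigidity for a screened energy, and we prove it in Section 3.
\smallskip

In three dimensions, the body-centred cubic lattice has the least Coulomb energy among lattices \cite{MN}. Stability under non-lattice displacements was proved for the quantization energy in \cite{AI,LX}. For Coulomb lattices, elastic constants and phonons have been computed numerically since Fuchs \cite{Fu}. Appendix B gives a proof of phonon stability for the fcc lattice which can be checked by hand.
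\smallskip

Lemma \ref{lF} is a variant of the inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}, and follows their proof. The use of the Bourgain--Brezis estimate \cite{BB} for crystals with defects is due to \cite{GLP,MSZ}. Decompositions of a measure by annuli appear in \cite{GNY}.
\medskip

Section 2 describes the ground state and the screening. Section 3 treats the energy of the ions, Section 4 the geometry of distorted crystals, and Section 5 the energy of the electrons. The main results are deduced in Section 6. The appendices contain a covering argument and the fcc computation.

\section{Periodic ground state and screening}

We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of $\la$, $\Ga$ and the state. The parameter $\la$ is always small. We put $\hat f(k)=\int f(x)e^{-ikx}dx$, and $\La^*$ is the reciprocal lattice. Passing to a sublattice of $\Ga$ multiplies all quantities per cell by the index, so we may enlarge the cell at will. Energies of $\La$ itself are taken per unit cell.

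A set is \emph{separated} if its mutual distances are at least $1/2$. Let $X^\circ$ consist of the ions with no other ion at distance less than $1/2$. Let $n_1$ be the number of the remaining ions per cell, and let $\cP\ge n_1$ be the number per cell of ordered pairs of distinct ions at distance less than $1/2$. Put
\[
\cN=\cD(X)+\cD(X^\circ)+\cP\quad(d=2),\qquad\qquad \cN=\|Du\|^2\quad(d=3).
\]
For $d=3$ we always assume $\max|Du|\le\ve_*$ with small $\ve_*$, so that $X=X^\circ$.

\subsection{The ground state}

Let $\mu_0$ be the Fermi level of the free gas, and let $E_*=\frac14\min_{k\in\La^*\setminus0}|k|^2$. Then
\begin{equation}\label{in}
\mu_0=2\pi<E_*=2\pi^2/\sqrt3\quad(d=2),\qquad
\mu_0=(3\pi^2)^{2/3}<E_*=3\pi^2/4^{2/3}\quad(d=3).
\end{equation}
Fix numbers $\mu_0<E_1<E_2<E_3<E_*$.

\begin{lemma}\label{lgs}
For $\Ga=\La$ the functional $E(\La,\cdot)$ has a unique minimizer $\ga_\la$, with density $\rho_\la$, and
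\[
\ga_\la=\one(H_\La<\mu),\qquad H_\La=-\Delta-\la G(\nu_\La-\rho_\la),\qquad \mu=\mu_0+O(\la).
\]
The function $r=G(1-\rho_\la)$ has the symmetries of $\La$, and $\|r\|_{H^2(\R^d/\La)}\lesssim\la$. On the ball $p^2\le E_3$ the lowest Bloch band of $H_\La$ is
\begin{equation}\label{om}
\omega(p)=p^2+O(\la^2)\quad\text{in every }C^k .
\end{equation}
All other Bloch eigenvalues exceed $E_2$.
\end{lemma}

\begin{proof}
The functional is convex and weakly lower semicontinuous in $\ga$, and strictly convex in $\rho_\ga$. So a minimizer exists, its density is unique and hence symmetric, and $\one(H_\La<\mu)\le\ga_\la\le\one(H_\La\le\mu)$ for some $\mu$. See \cite{CBL,CDL}; the argument is the same for $d=2$.

We have $G\nu_\La\in L^2$, and $\|\rho_\ga\|_2\lesssim1+\Tr(-\Delta\ga)$ by the Hoffmann-Ostenhof and Sobolev inequalities. Comparison with the free Fermi sea therefore gives $\|\rho_\la\|_2\lesssim1$. Hence the potential in $H_\La$ is $O(\la)$ as an operator from $H^2$ to $L^2$.

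For $p^2\le E_3$ the lowest free Bloch eigenvalue $p^2$ is simple and uniformly isolated. All other free eigenvalues are at least $E_3$. Analytic perturbation theory gives the claims on the bands; the first-order term in \eqref{om} vanishes because the potential has mean zero. It also gives Bloch functions $e^{ipx}(1+O(\la))$, uniformly in $x$. Thus $\mu=\mu_0+O(\la)$, the Fermi surface has measure zero, and $\rho_\la=1+O(\la)$.
\end{proof}

\subsection{The screened potential}

Fix a radial Schwartz function $\si\ge0$ with $\int\si=1$ such that
\begin{equation}\label{si}
\supp\hat\si\subset\{|k|\le1\},\qquad \hat\si(k)^2\le1-C_*k^2\ \text{ on }\supp\hat\si .
\end{equation}
The absolute constant $C_*\ge2$ is chosen in Lemma \ref{lLP}. A wide dilation of $|\psi|^2$, with radial $\hat\psi\in C_0^\infty$, has these properties. Note that $\si*\nu_\La=1$.

Define $w$ by $\hat w=(1-\hat\si)/k^2$. Then $\jb{x}^jw\in L^2$ for all $j$, and $w\ge0$ by Newton's theorem.

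Next we transplant $r$ to an arbitrary separated set $X$. Take $\zeta\in C_0^\infty$ with $\sum_{m\in\La}\zeta(\cdot-m)=1$. For $d=3$ put $r_X=\sum_{x\in X}(\zeta r)(\cdot-x)$. For $d=2$ put
\[
r_X(y)=\frac16\sum_{x\ne x'\in X}\phi(|x'-x|)\,(\zeta r)\big(R_{x'-x}^{-1}(y-x)\big).
\]
Here $\phi\in C_0^\infty(0,3\ell/2)$ equals one near $\ell$, and $R_v$ rotates a fixed shortest vector of $\La$ into the direction of $v$. In both cases $r_\La=r$ and $|r_X|\lesssim\la$. For general $X$ set
\begin{equation}\label{H}
H_X=-\Delta+\la V_X,\qquad V_X=\hat w(0)-w*\nu_{X^\circ}-r_{X^\circ}.
\end{equation}
This operator is covariant under motions. The $L^2$ norms of $V_X$ on unit balls are uniformly bounded, so $H_X\ge-1$. Finally, put
\[
W_\si(X)=W(X)-\tfrac12(\si*\nu_X,G\,\si*\nu_X).
\]

\begin{lemma}\label{ldual}
For $X=\La$ the operator \eqref{H} is that of Lemma \ref{lgs}. For every state,
\begin{align*}
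E(X,\ga)\ge\ &\mu n+2\Tr[(H_X-\mu)\ga]-\la(w*\nu_{X\setminus X^\circ},\rho_\ga)\\
&+\la W_\si(X)+\la\int_\T\Big(r_{X^\circ}\,\si*\nu_X-\frac12|\na r_{X^\circ}|^2\Big),
\end{align*}
with equality for $(\La,\ga_\la)$.
\end{lemma}

\begin{proof}
We have $G\nu_X=G\,\si*\nu_X+w*\nu_X-\hat w(0)$, which gives the first claim. With $f=\si*\nu_X-\rho_\ga$, the bracket in \eqref{E} equals
\[
W_\si(X)+\tfrac12(f,Gf)+(\hat w(0)-w*\nu_X,\rho_\ga).
\]
Since $f$ has mean zero, $\frac12(f,Gf)\ge(r_{X^\circ},f)-\frac12\|\na r_{X^\circ}\|_2^2$. Equality holds when $r_{X^\circ}=Gf$.
\end{proof}

\section{The energy of the ions}

\begin{proposition}\label{pion}
$W_\si(X)-nW(\La)\ge c\,\cN$.
\end{proposition}

In this section we prove this for $d=2$. The case $d=3$ is in Appendix B.

\subsection{The Fourier bound}

\begin{theorem}[{\cite[Sections 1.2 and 2.2]{OA1}, \cite{OA2}}]\label{tOA}
For each $\al>0$ there is a real radial Schwartz function $B$ on $\R^2$ such that, with $g(x)=e^{-\al|x|^2}$,
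\[
B\le g,\qquad\hat B\ge0,\qquad B=g\ \text{ on }\La\setminus0,\qquad\hat B=0\ \text{ on }\La^*\setminus0 .
\]
\end{theorem}

Below, $\sum'$ is the sum over $x\in X/\Ga$ and $y\in X\setminus\{x\}$.

\begin{lemma}\label{lLP}
There are $\eta_0,c>0$ and $C_*\ge2$ such that, with $\varphi(t)=(t-\ell)^2\one(t<\ell+\eta_0)$,
\[
W_\si(X)-nW(\La)\ge c{\sum}'\varphi(|x-y|)+\frac12\int_\T|\si*\nu_X-1|^2 .
\]
\end{lemma}

\begin{proof}
Put $A=g-B\ge0$ and $\hat\nu(k)=\sum_je^{-ikx_j}$. Write $G_\Ga$ as an integral of heat kernels $\frac\al\pi g$, where $\al=1/(4s)$. Poisson summation, as in \cite{CK,PS}, gives
\begin{equation}\label{LP}
2\big(W(X)-nW(\La)\big)=\int_0^\infty\frac\al\pi\Big[{\sum}'A(x-y)+\frac1n\sum_{k\in\Ga^*\setminus0}\hat B(k)|\hat\nu(k)|^2\Big]ds .
\end{equation}
All terms are nonnegative. We bound some of them from below. By the sign conditions, $\na A=0$ and $\Delta A\ge0$ on $\La\setminus0$, while $\na\hat B=0$ on $\La^*\setminus0$.

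i) \emph{Large $s$.} Poisson summation over $\La$ for $x\cdot\na A$ yields
\[
\frac\al\pi\hat A(0)=\sum_{k\in\La^*\setminus0}(sk^2-1)e^{-sk^2}.
\]
This is integrable over $s\ge1$. Since $A\ge0$, we have $\frac\al\pi\hat B(k)\ge e^{-sk^2}-\frac\al\pi\hat A(0)$. The integral of the right side over $s\ge1$ is at least $k^{-2}-C_*+1$, if $C_*$ is large. On $\supp\hat\si$ this is at least $\hat\si^2(k^{-2}+1)$, by \eqref{si}. So the second sum in \eqref{LP} contributes at least
\[
(\si*\nu_X,G\,\si*\nu_X)+\|\si*\nu_X-1\|_2^2 .
\]

ii) \emph{Large $\al$.} Poisson summation for $B$, $x\cdot\na B$ and $\Delta B$ gives
\[
B(0)\le\hat B(0)=\al\sum_{m\in\La}|m|^2g(m)\lesssim\al e^{-\al\ell^2},\qquad
-\Delta B(0)\le\sum_{m\ne0}\Delta g(m)\lesssim\al^2e^{-\al\ell^2}.
\]
These are bounds for $\int\hat B$ and $\int k^2\hat B$. As a function of the radius, $B(t)=(2\pi)^{-2}\int J_0(|k|t)\hat B(k)\,dk$, and $|J_0''(x)|\lesssim x^{-1/2}$. For $t\ge\ell/2$, H\"older's inequality therefore gives
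\[
|B''(t)|\lesssim\int|k|^{3/2}\hat B\lesssim\al^{7/4}e^{-\al\ell^2}.
\]
On the other hand, $g''\gtrsim\al^2e^{-\al\ell^2}$ on $[\ell/2,\ell+1/\al]$. Hence $A''\gtrsim\al^2e^{-\al\ell^2}$ on this interval for large $\al$, while $A(\ell)=A'(\ell)=0$. For $t\le\ell/2$ we have $A\ge e^{-\al\ell^2/4}-B(0)\ge\frac12e^{-\al\ell^2/4}$. Thus $A\ge c\varphi$ uniformly for $\al\in[\al_0,2\al_0]$, where $\al_0$ is large and $\eta_0=1/(2\al_0)$.
\end{proof}

\subsection{Configurations without excess energy}

\begin{lemma}\label{lLi}
Let $X\subset\R^2$ be any set with mutual distances at least $\ell$ and with $\si*\nu_X=1$. Then $X$ is a perfect crystal.
\end{lemma}

\begin{proof}
The Voronoi cells $C_x$ have bounded diameters, since $\si*\nu_X$ would be small in the middle of a large hole. By the theorem of Fejes T\'oth \cite{FT}, $a_x:=|C_x|-1\ge0$. Equality holds only for a regular hexagon with centre $x$ and inradius $\ell/2$.

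Moreover, $C_x$ lies within Hausdorff distance $C\sqrt{a_x}$ of such a hexagon. By compactness it suffices to check this for nearly regular cells. Then $x$ has six neighbours, at distances $\ell+t_i$ with $t_i\ge0$, and with consecutive angles $\pi/3+\beta_i$, where $\sum\beta_i=0$. Strict convexity of the tangent gives
\[
|C_x|\ge\frac{\ell^2}4\sum_i\tan\Big(\frac\pi6+\frac{\beta_i}2\Big)+c\sum_it_i\ge1+c'\sum_i(\beta_i^2+t_i),
\]
as required.

The Fourier transform of $\nu_X-1$ vanishes near the origin. So, for each $\psi\in C_0^\infty$, the function $\psi_R=\psi(\cdot/R)$ satisfies $\sum_x\psi_R(x)-\int\psi_R\to0$ as $R\to\infty$. Take $\psi\ge0$ equal to one on the unit disc and supported in $\{|x|<2\}$. Then
\[
\sum_x\psi_R(x)a_x=-\sum_x\int_{C_x}(\psi_R(y)-\psi_R(x))\,dy+o(1).
\]
Expand the integrand to second order; the remainders total $O(1/R)$. For a regular hexagon, the Taylor polynomial integrates to a fixed multiple of $\Delta\psi_R(x)$, and $\sum_x\Delta\psi_R(x)\to0$. Put $S(R)=\sum_{|x|\le R}a_x$. We obtain
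\[
S(R)\le\frac CR\sum_{R<|x|\le2R}\sqrt{a_x}+o(1)\le C\sqrt{S(2R)-S(R)}+o(1).
\]
In particular $1+S(R)\le C\sqrt{1+S(2R)}$. Since $S(R)\lesssim R^2$, iteration shows that $S$ is bounded. Then $S(2R)-S(R)\to0$, and so $S\equiv0$. All cells are therefore regular hexagons centred at their ions.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{pion} for $d=2$]
Define
\[
\cE(z)=\sum_{x\ne y\in X}\frac{\varphi(|x-y|)}{\jb{x-z}^3}+\int_{\R^2}\frac{|\si*\nu_X(y)-1|^2}{\jb{y-z}^3}\,dy .
\]
By Lemma \ref{lLP}, $\cP+\int_\T\cE\lesssim W_\si(X)-nW(\La)$. It remains to show that $\de_X^2+\de_{X^\circ}^2\lesssim\cE$.

Consider any sequence of configurations with $\cE(0)\to0$. They have $O(\jb{y}^{3/2})$ points in the unit disc around $y$. So a subsequence converges locally, and $\si*\nu_X$ passes to the limit. The limit satisfies the hypotheses of Lemma \ref{lLi}.

Consequently, if $\cE(z)$ is small, then within distance $20$ of $z$ both $X$ and $X^\circ$ are one and the same small perturbation of a perfect crystal. The edges of this triangulated patch have lengths $\ell+O(\sqrt{\cE(z)})$. They determine the patch up to a motion, in a Lipschitz way. Hence there is a perfect crystal $\La_z$ with
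\[
|\varrho_X-\varrho_{\La_z}|+|\varrho_{X^\circ}-\varrho_{\La_z}|\lesssim\sqrt{\cE(z)}\quad\text{within distance $10$ of }z .
\]
If $\cE(z)$ is not small, this bound is trivial.

For $|y-y'|\le1$ it follows that $|\varrho_{\La_y}(x)-\varrho_{\La_{y'}}(x)|\lesssim\sqrt{\cE(y)}\,\jb{x-y}$ for all $x$. Sum this along the segment from $z$ to $x$, using $\cE(y)\lesssim\jb{y-z}^3\cE(z)$. We get $|\varrho_X(x)-\varrho_{\La_z}(x)|\lesssim\jb{x-z}^{7/2}\sqrt{\cE(z)}$, and likewise for $X^\circ$.
\end{proof}

\section{Distorted crystals}

In this section and in Sections 5.1--5.3 we write $X$ for the separated set $X^\circ$, which has $n-n_1$ points per cell. We fix the exponent $N=1000$. Given $z$, let $H^s_k$ be the space with norm $\|\jb{\cdot-z}^k\psi\|_{H^s}$, and let $L^2_k=H^0_k$.

\subsection{The local Taylor expansion}

\begin{definition}
Let $\ve>0$ be small. A separated set is \emph{$\ve$-close at $z$} to a perfect crystal $\La'$ if, within distance $\ve^{-1/10}$ of $z$, it coincides with a set $\{m+u(m):m\in\La'\}$ such that
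\[
|u(m)|\le\min(\ve\jb{m-z}^5,\ 1/10).
\]
\end{definition}

For $d=2$ put $\de=\de_X$. For $d=3$ put $\de(z)=C\max_b|Du(b)|\jb{x_b-z}^{-2}$, where $x_b\in X$ is the displaced first endpoint of $b$ and $C$ is large. In both cases
\begin{equation}\label{temp}
\de(y)\lesssim\jb{y-z}^5\de(z),\qquad\int_\T\de^2\lesssim\cN,
\end{equation}
and $X$ is $\de(z)$-close at $z$ to some perfect crystal whenever $\de(z)$ is small. If $\de$ vanishes somewhere, then $X$ is a perfect crystal, and the estimates of Lemma \ref{lnull} and Proposition \ref{pel} are trivial. So we assume $\de>0$.

\begin{lemma}\label{lV}
Let $X$ be $\ve$-close to $\La$ at $z$, and let $U=V_X-V_\La$. Then
\[
\|U\|_{H^{-1}_{-N}}\lesssim\ve,\qquad
\Big\|U-\sum_mu(m)\cdot U_m\Big\|_{H^{-2}_{-N}}\lesssim\ve^2,\qquad
\|U_m\|_{H^{-1}_{-N}}\lesssim\jb{m-z}^{-N},
\]
with $U_m$ independent of $X$. The same holds for $(r_X-r)/\la$, with $H^1$ and $L^2$ in place of $H^{-1}$ and $H^{-2}$.
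\end{lemma}

\begin{proof}
Each term of $V_X$ is a rigidly moved copy of $w$ or of $\zeta r$. The motion and the coefficient depend smoothly on one or two ions. Each derivative with respect to the motion costs one Sobolev derivative, and we have $w\in L^2_k$ for all $k$ and $\|\zeta r\|_{H^2}\lesssim\la$. Now apply Taylor's formula term by term. The terms centred outside the ball of radius $\frac12\ve^{-1/10}$ have total norm $O(\ve^2)$.
\end{proof}

In the next definition $\theta$ is an angle modulo $\pi/3$, on which a motion acts by adding its angle of rotation. For $d=3$ all angles are to be omitted.

\begin{definition}
A function $F(X,z,\theta)$ is a \emph{regular field of size $a$} if it is invariant under motions, $|F|\le a$, and the following holds. There are coefficients with $|F'(z)|\le a$ and $|F_m(z)|\le a\jb{m-z}^{-N}$ such that
\[
\Big|F(X,z,\theta)-F(\La,z,0)-F'(z)\theta-\sum_mF_m(z)\cdot u(m)\Big|\le a\ve^2
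\]
whenever $X$ is $\ve$-close to $\La$ at $z$ and $|\theta|\le\ve$.
\end{definition}

\subsection{Cancellation of the linear terms}

Let $d=2$ and fix a small $\ve_1>0$. An \emph{edge} is a pair of ions at distance less than $6\ell/5$. Near the set $\{\de<\ve_1\}$ the edges form a triangulation, which is locally isomorphic to that of $\La$. Call a triangle \emph{good} if it meets this set.

On a good triangle $\tau$ we define the \emph{orientation} $\theta(z)$ as follows. Take an orientation-preserving affine map from a triangle of $\La$ onto $\tau$, and let $\theta(z)$ be the argument of its complex-linear part. It is well defined modulo $\pi/3$. Outside the good triangles put $\theta(z)=0$.

\begin{lemma}\label{lnull}
For a regular field of size $a$,
\[
\int_\T F(X,z,\theta(z))\,dz=n\int_{\R^d/\La}F(\La,z,0)\,dz+O(a\cN).
\]
\end{lemma}

\begin{proof}
Denote the integral on the right by $\bar F$.

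i) Let $d=3$. Extend $m\mapsto m+u(m)$ affinely over a $\La$-periodic triangulation. This gives a bi-Lipschitz map of $\R^3$. Integrate $F$ over the image of the cell at $m_0$, and use translation invariance. The result is
\[
\bar F+\sum_mg_m\cdot\big(u(m_0+m)-u(m_0)\big)+O(a\de^2),
\]
with $|g_m|\lesssim a\jb m^{-N}$ and $g_m$ independent of $m_0$. The linear terms cancel in the sum over $m_0\in\La/\Ga$.

ii) Let $d=2$. Take a good triangle $\tau$, and let $\de_\tau=\max_\tau\de$. After a motion, $X$ is $C\de_\tau$-close to $\La$ on a fixed triangle $\tau_0$ of $\La$, whose vertices are displaced to those of $\tau$. We may also arrange that $u$ vanishes at the first vertex and is parallel to the first edge at the second vertex.

Parametrize $\tau$ by $z_0+u(z_0)$, with $z_0\in\tau_0$ and $u$ interpolated affinely. We have $F(X,z_0+u(z_0),\theta)=F(X-u(z_0),z_0,\theta)$. The Jacobian and $\theta$ are smooth functions of the vertices. Hence
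\[
\int_\tau F=\tfrac12\bar F+\sum_mg_m\cdot u(m)+O(a\de_\tau^2),\qquad|g_m|\lesssim a\jb m^{-N}.
\]

Join $\tau_0$ to $m$ by a strip of $O(\jb m)$ triangles. With our normalization, $u(m)$ is a linear combination of the linearized elongations of the edges of the strip, with coefficients $O(\jb m)$. For an edge $b$ of $X$ within distance $\de_\tau^{-1/20}$ of $\tau$, the linearized elongation equals $|b|-\ell+O(\de_\tau^2\jb{\dist(\tau,b)}^{10})$. More distant edges contribute $O(a\de_\tau^2)$. Therefore
\begin{equation}\label{tri}
\int_\tau F=\tfrac12\bar F+\sum_{\dist(\tau,b)\le\de_\tau^{-1/20}}c(\tau,b)\,(|b|-\ell)+O(a\de_\tau^2),\qquad
|c(\tau,b)|\lesssim a\jb{\dist(\tau,b)}^{4-N}.
\end{equation}
Average this formula over the three choices of the first vertex. Then $c(\tau,b)$ depends only on the relative position of $\tau$ and $b$ in the oriented triangulation. The motions preserving $\La$ act transitively on its edges. So on $\La$ the sum $\bar c=\sum_\tau c(\tau,b)=O(a)$ does not depend on $b$.

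Now sum \eqref{tri} over the good triangles. Let $\de_b$ be the value of $\de$ at the midpoint of $b$. Then $\big||b|-\ell\big|\lesssim\de_b$. We claim that the total coefficient of $|b|-\ell$ is $\bar c+O(a\de_b)$. This is trivial unless $\de_b$ is small. If it is small, then by \eqref{temp} every triangle within distance $\de_b^{-1/100}$ of $b$ is good, and $b$ occurs in its sum. The other triangles contribute $O(a\de_b)$, which proves the claim.

Outside the good triangles $\de\ge\ve_1$. So this region has area $O(\cN)$, and all but $O(\cN)$ ions belong to six good triangles. The number of good triangles is thus $2n+O(\cN)$, and
\[
\int_\T F=n\bar F+\bar c\sum_b(|b|-\ell)+O(a\cN).
\]
Apply this to $F\equiv1$. In that case $\bar c>0$, because the area of a nearly equilateral triangle increases with each side. Since $|\T|=n$, we find $\sum_b(|b|-\ell)=O(\cN)$. The lemma follows.
\end{proof}

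\begin{cor}\label{cr}
We have $\int_\T r_X=O(\la\cN)$ and
\[
\int_\T\Big(r_X\,\si*\nu_X-\frac12|\na r_X|^2\Big)=-\frac n2\int_{\R^d/\La}|\na r|^2+O(\la\cN).
\]
\end{cor}

\begin{proof}
Convolve each integrand with a radial $\psi\in C_0^\infty$ of integral one. By Lemma \ref{lV} this gives regular fields of size $C\la$. For the gradient term we use
\[
\int\psi|\na r_X|^2=\int\psi|\na r|^2-2\int\dv(\psi\na r)(r_X-r)+\int\psi|\na(r_X-r)|^2 .
\]
Now apply Lemma \ref{lnull}, recalling that $r$ has mean zero.
\end{proof}

\subsection{The orientation field}

Write $|A|_\de=\int_A\de^2$.

\begin{lemma}\label{lor}
Let $d=2$, and let $A$ be a disc or an annulus with ratio of radii $8$. Then
\[
\min_{v\in\mathbb C}\int_A|e^{6i\theta}-v|^2\lesssim|A|_\de+|A|_\de^2 .
\]
\end{lemma}

\begin{proof}
Near a point where $\de<\ve_1$, map the triangulation of $X$ onto that of $\La$ by an orientation-preserving piecewise affine map. Mollify it at scale one, and regard the result $y$ as a complex function. Write $\partial y=e^{a-i\vartheta}$ and $\beta=\bar\partial y/\partial y$. Another choice of the map changes $y$ by a sixth root of unity as a factor and by an additive constant. So $a$, $\beta$ and $e^{6i\vartheta}$ are well defined in a neighbourhood of $\{\de<\ve_1\}$. There
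\[
|a|+|\beta|+|\na a|+|\na\vartheta|+|e^{6i\vartheta}-e^{6i\theta}|\lesssim\de .
\]
The identity $\bar\partial\partial y=\partial\bar\partial y$ reads
\[
i\bar\partial\vartheta=\bar\partial a-\partial\beta+O(\de^2).
\]
Since $\vartheta$ is real, this means that $\na\vartheta=\dv\Phi_0+O(\de^2)$, with a matrix field $\Phi_0=O(\de)$.

Let $\Psi$ be $e^{6i\vartheta}$ multiplied by a mollified indicator of $\{\de<\ve_1\}$. Wherever this cutoff differs from one, $\de\gtrsim1$. By the product rule we obtain, on the whole plane,
\[
|\Psi-e^{6i\theta}|\lesssim\de,\qquad\na\Psi=\dv\Phi+\Phi',\qquad|\Phi|\lesssim\de,\quad|\Phi'|\lesssim\de^2 .
\]

By the theorem of Bourgain and Brezis \cite{BB}, every $f\in L^2(A)$ with mean zero equals $\dv Z$ for some $Z\in H^1_0(A)$ with $\|Z\|_\infty+\|\na Z\|_2\lesssim\|f\|_2$. This bound is invariant under dilations. Hence
\[
\Big|\int_A\Psi f\Big|=\Big|\int_A\na\Psi\cdot Z\Big|\lesssim\big(\|\Phi\|_{L^2(A)}+\|\Phi'\|_{L^1(A)}\big)\|f\|_2 ,
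\]
and the lemma follows by duality.
\end{proof}

\begin{lemma}\label{lpart}
Let $M\ge1$. After enlarging the cell, there is a $\Ga$-periodic family of bounded open sets $A_i$, Lipschitz functions $\eta_i\ge0$ vanishing outside $A_i$, and angles $\theta_i$, with the following properties. The sets have bounded overlap, $\sum\eta_i^2=1$, and, summing over one period,
\[
\sum_i\int|\na\eta_i|^2\lesssim\frac\cN M,\qquad\qquad\sum_i\int_{A_i}|e^{6i\theta}-e^{6i\theta_i}|^2\lesssim M\cN .
\]
\end{lemma}

For $d=3$ the second bound is void, and any regular partition on a large enough scale will do. The case $d=2$ is proved in Appendix A.

\section{The energy of the electrons}

Put $\Omega(X)=\Tr[(H_X-\mu)\ga_X]=-\Tr(H_X-\mu)_-$. The following is the central estimate of the paper.

\begin{proposition}\label{pel}
$\Omega(X)\ge n\Omega(\La)+\frac\la2\hat w(0)\,n_1-C\la^2\cN$.
\end{proposition}

\subsection{The effective operator}

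Let an operator $A_X$ depend covariantly on $X$. We call it \emph{local} if it has two properties, uniformly in $\la$, $X$ and $z$. First, it is bounded on the spaces $L^2_k$. Second, there is a number $k_1$ such that, whenever $X$ is $\ve$-close to $\La$ at $z$,
\[
A_X=A_\La+\sum_mu(m)\cdot A_m+O(\ve^2),\qquad\|A_m\|\lesssim\jb{m-z}^{-N},
\]
in the norm of operators from $L^2_k$ to $L^2_{k-k_1}$. Only finitely many weights $k$ will be used, so $\la_0$ may depend on them.

Sums and products of local operators are local. So is $\la^{-2}[(1-\la^2A_X)^{-1/2}-1]$. Indeed, the expansion of $A_X^j$ has $O(j^2)$ terms with at most two varied factors each, and so the power series converges in all the norms involved.

\begin{lemma}\label{lloc}
For $f\in C_0^\infty(\R)$ we have $f(H_X)=f(-\Delta)+\la f^{(1)}+\la^2f^{(2)}$. The operators $f^{(1)}$ and $f^{(2)}$ are local, and $f^{(1)}$ is linear in $V_X$.
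\end{lemma}

\begin{proof}
Let $R$ and $R_0$ be the resolvents of $H_X$ and $-\Delta$ at a nonreal point $\xi$ of a bounded set. Commuting the weights through them shows that they map $H^{s-2}_k$ to $H^s_k$ for $s=0,1,2$, with norms $O(|\operatorname{Im}\xi|^{-C})$. The potential $V_X$ is bounded in the opposite direction. We have
\[
R=R_0-\la R_0V_XR_0+\la^2R_0V_XRV_XR_0 .
\]
By the Helffer--Sj\"ostrand formula, it suffices to show that the last two products are local, with constants polynomial in $|\operatorname{Im}\xi|^{-1}$.

Expand them in $U=V_X-V_\La$ by the resolvent identity. This gives terms with one factor $U$ and all other factors taken at $\La$, and remainders with two factors $U$. For $d\le3$, functions in $H^2$ are multipliers of $H^1$ and of $H^2$. Therefore, with a loss of $N$ in the weight,
\[
\|U\|_{H^2\to H^{-2}}\lesssim\|U\|_{H^{-2}_{-N}},\qquad
\|U\|_{H^2\to H^{-1}}+\|U\|_{H^1\to H^{-2}}\lesssim\|U\|_{H^{-1}_{-N}} .
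\]
We apply the first bound to the linear terms. We apply the second to the remainders, in which the operator between the two factors $U$ maps $H^{-1}$ to $H^1$. Lemma \ref{lV} completes the proof.
\end{proof}

We choose three smooth cutoffs, with bounds uniform in $\la$.
\begin{itemize}
\item $q\in C_0^\infty(-2,E_1)$ is nonnegative, nonincreasing on $[-1,\infty)$, and $q(t)^2=1+\mu-t$ on $[-1,\mu+c_0]$, with a small fixed $c_0>0$.
\item $f\in C_0^\infty(-3,E_2)$ satisfies $0\le f\le1$, and $f=1$ on $[-2,E_1]$.
\item $\chi(p)$ is radial, $0\le\chi\le1$, $\chi=1$ for $p^2\le E_2$, and $\chi=0$ for $p^2\ge E_3$.
\end{itemize}
Write $q$, $f$, $\chi$ for $q(H_X)$, $f(H_X)$, $\chi(-i\na)$, and define
\[
S=1-f(1-\chi^2)f,\qquad Y=qS^{-1/2}f\chi,\qquad T_X=1-Y^*Y .
\]
Let $h(p)=1-q(\omega(p))^2$ for $p^2\le E_3$, and $h(p)=1$ otherwise. Let $h_\theta$ be $h$ rotated by $\theta$, and let $h^0(p)=1-q(p^2)^2$. We use the same letters for the corresponding Fourier multipliers.

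\begin{lemma}\label{lT}
i) $T_X=h^0+\la\chi T_1\chi+\la^2\chi T_2\chi$, where $T_1=-(q^2)^{(1)}$ and $T_2$ are local.

ii) $T_\La=h$.

iii) $\Omega(X)\ge-\Tr(T_X)_--C\la^4\cN$.
\end{lemma}

\begin{proof}
i) Since $(1-\chi^2)f(-\Delta)=0$, we have $1-S=(f-f(-\Delta))(1-\chi^2)(f-f(-\Delta))$. So $1-S$ and $S^{-1/2}-1$ are $\la^2$ times local operators. Now use $fq^2f=q^2$ and Lemma \ref{lloc}.

ii) From $f\chi^2f=S-(1-f^2)$ and $(1-f^2)q=0$ we get
\[
q^2=YY^*+J,\qquad J=q(S^{-1/2}-1)(1-f^2)(S^{-1/2}-1)q\ge0 .
\]
Let $X=\La$. By Lemma \ref{lgs}, in each Bloch fibre $f$ is a multiple of the projection onto the lowest eigenvector. Hence $S$ commutes with $H_\La$, and $J=0$. In the fibre at a point $p$ of the Brillouin zone, $\chi$ is a multiple of the projection onto $e^{ipx}$, because $E_3<E_*$. So the same is true of $Y^*Y$. It has the same nonzero eigenvalues as $YY^*=q^2$, which proves ii).

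iii) The functions $t-\mu$ and $1-q(t)^2$ have the same negative part on $[-1,\infty)$. Hence
\[
\Omega(X)=-\Tr(1-YY^*-J)_-\ge-\Tr(1-Y^*Y)_--\Tr J .
\]
Since $J=fJf=Jf^2$, we have $\Tr(\chi J\chi)=\Tr(JS)\ge\frac12\Tr J$.

For a local operator $A_X$, the kernel $(\chi A_X\chi)(z,y)$ is its matrix element between Schwartz functions centred at $z$ and at $y$. So the kernel is $O(\jb{z-y}^{-N})$, and each term of its expansion at $z$ carries the same decay factor. In particular, $(\chi J\chi)(z,z)$ is a regular field of size $C\la^4$. It vanishes on $\La$, so Lemma \ref{lnull} gives $\Tr J\lesssim\la^4\cN$.
\end{proof}

The same remark on kernels, together with i), ii) and \eqref{om}, gives for every angle $\theta'$
\begin{equation}\label{ker}
|(T_X-h_{\theta'})(z,y)|\lesssim\big(\la\de(z)+\la^2|e^{6i\theta(z)}-e^{6i\theta'}|\big)\jb{z-y}^{-N}.
\end{equation}
Indeed, if $\de(z)$ is small, we compare $T_X$ with the operator of the nearby perfect crystal, whose angle is $\theta(z)+O(\de(z))$. Otherwise we compare both operators with $h^0$.

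\subsection{Perturbations of the Fermi sea}

Let $\Pi_\theta=\one(h_\theta<0)$, and let $\tr$ denote the ordinary trace on $L^2(\R^d)$.

\begin{lemma}\label{lF}
Let $K$ be self-adjoint, with $|K(x,y)|\le\kappa(x)\jb{x-y}^{-N}$, where $\kappa\in L^2$ and $\|\kappa\|_\infty$ is small. Let $Q$ be of trace class, with $0\le\Pi_\theta+Q\le1$. Then
\[
\tr[(h_\theta+K)Q]\ge-C\|\kappa\|_2^2 .
\]
\end{lemma}

\begin{proof}
We may take $\theta=0$. Put $P_-=\one(h<0)$, $P_+=\one(0\le h<c_0)$ and $P_\infty=\one(h\ge c_0)$. The hypothesis on $Q$ gives
\[
Q^2\le P_-^\perp QP_-^\perp-P_-QP_- ,
\]
and both terms on the right are nonnegative. Hence $t:=\tr(hQ)\ge\tr(|h|Q^2)$. It suffices to prove
\[
|\tr KQ|\le C\|\kappa\|_2\sqrt t+C\|\kappa\|_\infty t .
\]
We treat the blocks of $Q$ separately.

i) The block $P_\infty QP_\infty\ge0$ has trace at most $t/c_0$, and $\|K\|\lesssim\|\kappa\|_\infty$. The other blocks containing $P_\infty$ have Hilbert--Schmidt norm $O(\sqrt t)$, and that of $K$ is $O(\|\kappa\|_2)$.

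ii) Let $Q_\pm=\pm P_\pm QP_\pm$, so that $0\le Q_\pm\le P_\pm$. Let $\rho(x)=Q_\pm(x,x)$, and let $\rho_s$ be the density of $Q_\pm$ compressed to $\{|h|>s\}$. The set $\{|h|\le s,\ h<c_0\}$ has measure $O(s)$, so $\sqrt\rho\le\sqrt{\rho_s}+\sqrt{Cs}$. Following Rumin \cite{Ru}, we get
\[
t\ge\tr(|h|Q_\pm)=\int_0^\infty\!\!\int\rho_s\,dx\,ds\ge\int\!\!\int_0^\infty\big(\sqrt\rho-\sqrt{Cs}\big)_+^2\,ds\,dx\gtrsim\int\rho^2 .
\]
Since $|Q_\pm(x,y)|^2\le\rho(x)\rho(y)$, it follows that $|\tr KQ_\pm|\lesssim\|\kappa\|_2\sqrt t$.

iii) It remains to treat $P_+QP_-$ and its adjoint. Write $K=\int K(x,x-v)\tau_v\,dv$, with translations $\tau_v$. Then $|\hat K(p,p')|\le b(p-p')$ for a function $b$ with $\|b\|_2\lesssim\|\kappa\|_2$. By the Cauchy--Schwarz inequality, these blocks contribute at most $C\|\kappa\|_2\sqrt t\,\sup_kL(k)^{1/2}$, where
\[
L(k)=\int_{h(p)<0\le h(p+k)<c_0}\frac{dp}{\omega(p+k)-\omega(p)} .
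\]
Let $v(s)$ be the measure of the part of the domain where the denominator is at most $s$. We always have $v(s)\lesssim|k|$, since $p$ lies within distance $|k|$ of the Fermi surface.

Now let $s\le|k|$. On this part of the domain, $|\omega(p)-\mu|\le s$ and $|g(p)|\le s/|k|$, where
\[
g(p)=\frac{\omega(p+k)-\omega(p)}{|k|}=2p\cdot\frac k{|k|}+|k|+O(\la^2)\quad\text{in }C^3 .
\]
Here $\omega-p^2$ has been extended smoothly to $\R^d$. The level surfaces of $\omega$ near $\mu$ are nearly spheres. Along their meridians with axis $k$ we have $|g'|+|g''|\ge c$. Hence $v(s)\lesssim s(s/|k|)^{1/2}$ for small $s$; for other $s\le|k|\lesssim1$ this bound is trivial. Summing $v(s)/s$ over dyadic $s$ gives $L(k)\lesssim1$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Proposition \ref{pel}]
Take the partition of Lemma \ref{lpart} with $M=\la^{-2}$. Put $o_i=|e^{6i\theta}-e^{6i\theta_i}|$ and $\eta_i'=(1-\eta_i^2)^{1/2}$. We have $|\na\eta_i'|^2\le\one_{A_i}\sum_j|\na\eta_j|^2$. So the bounded overlap gives
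\begin{equation}\label{cost}
\sum_i\int\big(|\na\eta_i|^2+|\na\eta_i'|^2\big)+\sum_i\int_{A_i}\big(\la^2\de^2+\la^4o_i^2\big)\lesssim\la^2\cN .
\end{equation}
We will use three times the elementary bound
\begin{equation}\label{IMS}
\iint\jb{x-y}^{-N}|\eta(x)-\eta(y)|^2\,dx\,dy\lesssim\int|\na\eta|^2 .
\end{equation}

i) \emph{Cutting the state.} Write $T=T_X$ and $P=\one(T<0)$. The range of $P$ has Fourier support in $\supp\chi$, so the kernel of $P$ is bounded. The kernel of $T-1$ is $O(\jb{x-y}^{-N})$. Also $1-\sum\eta_i(x)\eta_i(y)=\frac12\sum|\eta_i(x)-\eta_i(y)|^2$. Thus \eqref{cost} and \eqref{IMS} give
\[
-\Tr T_-=\Tr(TP)=\sum_i\tr(T\eta_iP\eta_i)+O(\la^2\cN).
\]

ii) \emph{Completing each piece by a Fermi sea.} Put $\Pi_i=\Pi_{\theta_i}$ and
\[
K_i=\one_{A_i}(T-h_{\theta_i})\one_{A_i},\qquad Q_i=\eta_iP\eta_i+\eta_i'\Pi_i\eta_i'-\Pi_i .
\]
Then $0\le\Pi_i+Q_i\le1$. The operator $Q_i$ is of trace class, since $\eta_i$ and $1-\eta_i'$ have compact support, while $P$ and $\Pi_i$ have compact Fourier support. The difference $Q_i-\eta_i(P-\Pi_i)\eta_i$ has the kernel
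\[
-\tfrac12\Pi_i(x,y)\big(|\eta_i(x)-\eta_i(y)|^2+|\eta_i'(x)-\eta_i'(y)|^2\big),
\]
and its trace is zero. Therefore
\[
\sum_i\tr\big[T\eta_i(P-\Pi_i)\eta_i\big]=\sum_i\tr\big[(h_{\theta_i}+K_i)Q_i\big]+O(\la^2\cN)\ge-C\la^2\cN .
\]
The last step uses Lemma \ref{lF}, \eqref{ker} and \eqref{cost}.

iii) \emph{Restoring the true orientation.} Define $F(X,z,\theta)=\operatorname{Re}(T_X\Pi_\theta)(z,z)$. By \eqref{IMS},
\[
\sum_i\tr(T\eta_i\Pi_i\eta_i)=\sum_i\int\eta_i^2(z)F(X,z,\theta_i)\,dz+O(\la^2\cN).
\]
By \eqref{om}, the Fermi surface is a radial graph which differs from the sphere $p^2=\mu$ by $O(\la^2)$ in $C^2$. So the kernel of $\Pi_i-\Pi_{\theta(z)}$ is $O(\la^2o_i(z))$. The symbol $h_{\theta(z)}(\Pi_i-\Pi_{\theta(z)})$ is nonnegative. Hence \eqref{ker} with $\theta'=\theta(z)$ gives
\[
F(X,z,\theta_i)\ge F(X,z,\theta(z))-C\la^3\de(z)o_i(z).
\]
The last term is controlled by \eqref{cost}. Together with Lemma \ref{lT} iii), we have shown that
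\[
\Omega(X)\ge\int_\T F(X,z,\theta(z))\,dz-C\la^2\cN .
\]

iv) \emph{The remaining integral.} Let $\Pi^0=\one(-\Delta<\mu)$. The kernel of $\Pi_\theta-\Pi^0$ and its first two $\theta$-derivatives are $O(\la^2\jb{x-y}^2)$. Since $h^0$ is radial, $(h^0\Pi_\theta)(z,z)$ is a constant. So Lemma \ref{lT} i) gives
\[
F(X,z,\theta)=\text{const}+\la\operatorname{Re}(\chi T_1\chi\Pi^0)(z,z)+F_2(X,z,\theta),
\]
where $F_2$ is a regular field of size $C\la^2$. On the range of $\Pi^0$ we have $\chi=1$ and $(q^2)'=-1$. By cyclicity of the trace, the middle term integrates to
\[
\la\Tr(V_X\Pi^0)=\la\big(\tfrac12+O(\la)\big)\int_\T V_X=\tfrac\la2\hat w(0)n_1+O(\la^2\cN),
\]
where we used Corollary \ref{cr}. For $X=\La$ this integral vanishes, and $F(\La,z,0)=\Omega(\La)$ by Lemma \ref{lT} ii). It remains to apply Lemma \ref{lnull} to $F_2$.
\end{proof}

\subsection{Close ions}

We return to a general set $X$ in the plane, and put $v=w*\nu_{X\setminus X^\circ}\ge0$.

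\begin{lemma}\label{lcl}
For every $0<\ve<1$,
\[
\la(v,\rho_\ga)\le\la\hat w(0)n_1+\cK(X,\ga)+(C\ve\la+C_\ve\la^2)\cP .
\]
\end{lemma}

\begin{proof}
We have $\int_\T v=\hat w(0)n_1$. The function $w*w$ is bounded and decays rapidly. Counting ions in squares of diameter less than $1/2$ therefore gives $\int_\T v^2\lesssim\cP$.

Let $P=\one(H_X\le\mu+\ve)$ and $\ga'=P^\perp\ga P^\perp$. Then $\ga\le(1+\ve)P+(1+\ve^{-1})\ga'$.

Take a smooth cutoff $0\le\psi\le1$ which equals one on $[-1,\mu+\ve]$ and vanishes above $\mu+2\ve$. By the resolvent bounds in the proof of Lemma \ref{lloc}, the operator $\psi(H_X)-\psi(-\Delta)$ from $H^{-2}$ to $L^2$ has norm at most $C_\ve\la$. Point masses belong to $H^{-2}$. Hence
\[
P(x,x)\le\psi(H_X)^2(x,x)\le\tfrac12+C\ve+C_\ve\la .
\]

On the range of $P^\perp$ we have $H_X-\mu\ge c\ve(-\Delta)$ in the sense of forms. The planar Lieb--Thirring inequality, which follows per cell by Rumin's argument above, gives
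\[
\int_\T\ga'(x,x)^2dx\lesssim\Tr(-\Delta\ga')\le C_\ve\cK .
\]
So $\ga'$ contributes at most $C_\ve\la\sqrt{\cP\cK}\le\cK+C_\ve'\la^2\cP$.
\end{proof}

\section{Crystallization and orbital stability}

\begin{proof}[Proof of Theorems \ref{t2} and \ref{t3}]
In Lemma \ref{ldual} write $\Tr[(H_X-\mu)\ga]=\Omega(X)+\cK$, and subtract the equality for $(\La,\ga_\la)$. Note that $(r_{X^\circ},\si*\nu_{X\setminus X^\circ})=O(\la n_1)$. Now apply Propositions \ref{pion} and \ref{pel}, Corollary \ref{cr} and, for $d=2$, Lemma \ref{lcl}. The terms $\la\hat w(0)n_1$ cancel, and we obtain
\[
E(X,\ga)-ne_\la\ge\cK+\la\,(c-C\ve-C_\ve\la)\,\cN .
\]
Choose first $\ve$ and then $\la_0$ small. This proves both inequalities.

If $d=2$ and $E=ne_\la$, then $\cD(X)=0$, so $X$ is a perfect crystal. Then $\cK=0$ forces $\ga=\ga_X$, because $\mu$ is not an eigenvalue of $H_\La$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cst}]
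For $d=2$ apply Theorem \ref{t2} at each time. For $d=3$, Theorem \ref{t3} applies as long as $\max|Du|\le\ve_*$. It then gives $\max|Du|^2\le\ve/(c\la)<\ve_*^2$. By continuity the value $\ve_*$ is never reached.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cfin}]
Take a partition $\sum\eta_i^2=1$ of $\T$ into a fixed number of pieces which lift injectively to the plane, with $|\na\eta_i|\lesssim1/j$. Given $\ga$ on $L^2(\T)$, sum all lifts of the operators $\eta_i\ga\eta_i$. The result is a periodic operator on $L^2(\R^2)$, lying between $0$ and $1$, with the same density. The kinetic energy increases by $\int_\T\rho_\ga\sum|\na\eta_i|^2\lesssim1$. So by Theorem \ref{t2} the energy of the finite crystal is at least $ne_\la+c\la\cD(X)-C$.

Conversely, apply one lift of each $\eta_i$ to both sides of $\ga_\la$, transplant the pieces to $\T$, and add them. This gives a state with energy at most $ne_\la+C$.
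\end{proof}

\appendix
\section{Covering by discs and annuli}

We prove Lemma \ref{lpart} for $d=2$. Discs alone would not suffice, since an isolated cluster of defects would need discs at every larger scale.

i) \emph{The centres.} Let $L(z)$ be the radius of the disc $B_z$ centred at $z$ with $|B_z|_\de=M$. Since $\de$ is periodic and $0<\de\le1$, the function $L$ is Lipschitz and is bounded above and below. Enlarge the cell so that all periods are much longer than $2^{30}\max L$.

On $\T$, choose disjoint open discs $B_p$ one after another, each time of the least available radius. Their centres form a set $P$ with $\#P\lesssim\cN/M$. Every $B_z$ meets a chosen disc which is not larger. Thus $\varrho(z):=\dist(z,P)\le2L(z)$, and so
\begin{equation}\label{mass}
|A|_\de\le M\quad\text{for the disc $A$ with centre $z$ and radius }\varrho(z)/2 .
\end{equation}

Define nested sets $P_j$ as follows. Put $P_j=P$ for very negative $j$, and let $P_{j+1}$ be a maximal subset of $P_j$ with mutual distances at least $2^{j+1}$. Each point of $P$ is within $2^{j+1}$ of $P_j$. The \emph{level} of $p$ is the last $j$ with $p\in P_j$. We identify these sets with their periodic lifts.

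ii) \emph{Discs.} Let $2^j\le\varrho(x)<2^{j+1}$. Call $x$ \emph{thick} if some point of $P$ within $2^{j+20}$ of $x$ has level in $[j-10,j+10]$. By the Vitali argument, the thick points are covered by discs with thick centres $x$ and radii $\varrho(x)/8$, whose doubles have bounded overlap. Each point of $P$ accounts for boundedly many of them. So there are $O(\#P)$ such discs.

iii) \emph{Annuli.} Call a pair $(p,j)$ \emph{empty} if $p\in P_{j+6}$ and no $p'\in P$ satisfies $2^{j-3}<|p'-p|<2^{j+4}$. Its ring and its enlarged ring are
\[
C_j=\{2^j\le|x-p|\le2^{j+1}\},\qquad C_j^*=\{2^{j-1}<|x-p|<2^{j+2}\}.
\]
On $C_j^*$ we have $2^{j-2}\le\varrho\le2^{j+2}$. Hence $|C_j^*|_\de\lesssim M$ by \eqref{mass}, and the enlarged rings have bounded overlap.

Every point $x\notin P$ which is not thick lies in such a ring. To see this, take $p\in P_{j-10}$ within $2^{j-9}$ of the point of $P$ nearest to $x$. Since $x$ is not thick, $p\in P_{j+11}$. Any $p'\in P$ within $2^{j+9}$ of $p$ is within $2^{j-9}$ of a point of $P_{j-10}$. For the same reason this point lies in $P_{j+11}$, and so it equals $p$. Thus $(p,j)$ and $(p,j+1)$ are empty, and one of their rings contains $x$.

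A \emph{neck} is the union of the rings $C_j$ over a maximal run of consecutive $j$ for which $(p,j)$ is empty. If the run is unbounded below, we add the point $p$; this covers $P$.

There are $O(\#P)$ necks. Indeed, let $j$ be the last index of a run. Then either $p$ has level $j+6$, or some $p'\in P$ has $2^{j+4}\le|p'-p|<2^{j+5}$. In the second case take $p''\in P_{j+2}$ within $2^{j+3}$ of $p'$. Then $0<|p''-p|<2^{j+6}$, so the level of $p''$ lies in $[j+2,j+5]$. In both cases the neck is assigned to a point of $P$ which has level $j+O(1)$ and lies within $2^{j+6}$ of $p\in P_{j+6}$. Each point is used boundedly many times.

iv) \emph{The partition.} Let the $A_i$ be the doubled discs and the necks with their rings enlarged. Choose cutoffs $\zeta_i\ge0$ which equal one on the original sets, vanish outside $A_i$, and have $\int|\na\zeta_i|^2\lesssim1$. Put $\eta_i=\zeta_i(\sum_j\zeta_j^2)^{-1/2}$. Then
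\[
\sum_i\int|\na\eta_i|^2\le\sum_i\int|\na\zeta_i|^2\lesssim\#P\lesssim\cN/M .
\]

We claim that for each $i$ there is a constant $v$ with $\int_{A_i}|e^{6i\theta}-v|^2\lesssim M|A_i|_\de$. For discs this is Lemma \ref{lor} and \eqref{mass}. For a neck with last index $j_0$, let $v_j$ be the mean of $e^{6i\theta}$ over $C_j^*$, and let $b_j^2=M|C_j^*|_\de$. Lemma \ref{lor} gives $\int_{C_j^*}|e^{6i\theta}-v_j|^2\lesssim b_j^2$. Consecutive rings overlap, so
\[
2^j|v_j-v_{j_0}|\lesssim\sum_{j\le k\le j_0}2^{j-k}b_k .
\]
Young's inequality for sums proves the claim with $v=v_{j_0}$. Replacing $v$ by a nearest point $e^{6i\theta_i}$ of the unit circle at most doubles $|e^{6i\theta}-v|$. Summation over $i$ finishes the proof. \qed

\section{Phonons of the fcc lattice}

We prove Proposition \ref{pion} for $d=3$. Dilate by $2^{1/3}$, so that $\La=\{m\in\Z^3:m_1+m_2+m_3\text{ even}\}$. Conditions \eqref{si} are preserved. Up to a positive factor and a constant per ion,
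\[
W_\si(X)=\tfrac12{\sum}'U(x-y),\qquad\hat U(k)=4\pi(1-\hat\si^2)/k^2 .
\]
Away from the origin, $U$ is smooth and decays rapidly with all its derivatives.

Expand in $u$. The linear term vanishes by periodicity, and the cubic remainder is $O(\ve_*\|Du\|^2)$. The symbol of the quadratic term is half of
\[
\Sigma(k)=\sum_{m\ne0}(1-\cos km)\,\na^2U(m).
\]
Put $c_i=\cos k_i$, $s_i=\sin k_i$, $\Theta=\sum_{i<j}(c_i-c_j)^2$ and
\[
P=\frac14\sum_{|m|^2=2}(1-\cos km)=\sum_{i<j}(1-c_ic_j)=\frac12\Theta+|s|^2 .
\]
By Plancherel's theorem, the next lemma implies the proposition when $\ve_*$ is small.

\begin{lemma}
$v\cdot\Sigma(k)v\ge0.0009\,P$ for all $k$ and all unit vectors $v\in\R^3$.
\end{lemma}

\begin{proof}
We may assume that $|k|=\dist(k,\La^*)$, so that $k^2\le5\pi^2/4<13$. We use the Ewald splitting $U=U_1+U_2$ with $t=2/9$:
\[
U_1(m)=\frac{\erfc x}{|m|},\quad x^2=\frac98|m|^2;\qquad\qquad\hat U_2(k)=4\pi\,\frac{e^{-tk^2}-\hat\si^2}{k^2}.
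\]
Then $\na^2U_1(m)=a\,m\otimes m/|m|^2-b$, where
\[
b=\frac{\erfc x+\frac2{\sqrt\pi}xe^{-x^2}}{|m|^3},\qquad a=3b+\frac4{\sqrt\pi}\Big(\frac98\Big)^{3/2}e^{-x^2}.
\]
On the shells $|m|^2=2$ and $|m|^2=4$ the values are, with errors below $10^{-6}$,
\[
a_1=0.508993,\quad b_1=0.075056,\qquad a_2=0.040899,\quad b_2=0.003661 .
\]

i) \emph{The first two shells} contribute exactly
\[
a_1\Big[\sum_iv_i^2\sum_{j\ne i}\big((c_i-c_j)^2+s_j^2\big)+2(s\cdot v)^2\Big]-4b_1P+4a_2\sum_iv_i^2s_i^2-4b_2|s|^2 .
\]
Put $A=a_1-4b_1-4b_2$ and $B=4(b_1+b_2-a_2)$. Lower the coefficient of $(s\cdot v)^2$ from $2a_1$ to $(A+B)/2>0$, and use
\[
\sum_{j\ne i}(c_i-c_j)^2\ge\frac\Theta3,\qquad(s\cdot v)^2\ge\sum_iv_i^2\Big(s_i^2-\sum_{j\ne i}s_j^2\Big).
\]
The contribution is then at least
\[
\Big(\frac{a_1}3-2b_1\Big)\Theta+\frac{A-B}2|s|^2\ge0.0195\,\Theta+0.0214\,|s|^2\ge0.0214\,P .
\]

ii) \emph{The other shells.} We drop the positive terms containing $a$. If $m$ is a sum of $j$ shortest vectors $m_l$, then $1-\cos km\le j\sum_l(1-\cos km_l)$. So the average of $1-\cos km$ over the cubic orbit of $m$ is at most $j^2P/3$. One can take $j=\max(|m|_\infty,|m|_1/2)\le|m|$, and $j=2$ for the $24$ vectors with $|m|^2=6$.

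For $|m|^2=6,8,10$ we have $b<2.5\cdot10^{-4}$, $1.95\cdot10^{-5}$, $1.63\cdot10^{-6}$, and the resulting weights are $32$, $32$, $80$. All further shells add less than $2\cdot10^{-5}$. The contribution is therefore at least $-0.0088\,P$.

iii) \emph{The smooth part.} By Poisson summation, $U_2$ contributes
\[
\frac12\sum_{\xi\in\La^*}\Big[(v\cdot(k+\xi))^2\,\hat U_2(k+\xi)-(v\cdot\xi)^2\,\hat U_2(\xi)\Big].
\]
By \eqref{si}, the term $\xi=0$ is at least $\frac{2\pi}{13}(v\cdot k)^2e^{-tk^2}$.

In the other terms $\hat\si$ vanishes, so that $\hat U_2(p)=4\pi\int_t^\infty e^{-\tau p^2}d\tau$. Use $e^{-2\tau k\xi}\ge1-2\tau k\xi$. The average of $(v\cdot(k+\xi))^2(1-2\tau k\xi)$ over a cubic orbit equals $\xi^2/3+(v\cdot k)^2(1-4\tau\xi^2/3)$. So these terms sum to at least
\[
-\frac{2\pi}3\sum_{\xi\ne0}\int_t^\infty\xi^2e^{-\tau\xi^2}\Big[1-e^{-\tau k^2}+4\tau(v\cdot k)^2e^{-tk^2}\Big]d\tau .
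\]
The first shells of $\La^*$ have $\xi^2=3\pi^2,4\pi^2,8\pi^2$, and contain $8$, $6$, $12$ vectors. Hence $\sum_{\xi\ne0}e^{-t\xi^2}<0.01205$ and $t+\xi^{-2}<0.256$. The part with $(v\cdot k)^2$ is absorbed by the term $\xi=0$, since $\frac43\cdot0.256\cdot0.01205<\frac1{13}$. The rest is at least
\[
-0.02524\,\min(1,\ 0.256\,k^2)\ge-0.00647\,\min(4,k^2).
\]

iv) \emph{Comparison with $P$.} We claim that $P\ge\frac59\min(4,k^2)$. The inequality $1-\cos x\ge x^2/2-x^4/24$ gives $P\ge k^2-|k|^4/9$, which proves the claim for $|k|\le2$.

At a critical point of $P$ we have $s_i(c_j+c_l)=0$ whenever $\{i,j,l\}=\{1,2,3\}$. If some $s_i\ne0$, then $P=3+c_j^2\ge3$. Otherwise $P=4$ or $k\in\La^*$. So the minimum of $P$ over $\{\dist(k,\La^*)\ge2\}$ is either attained on the boundary or is at least $3$. This proves the claim.

Thus $U_2$ contributes at least $-0.0117\,P$. Finally, $0.0214-0.0088-0.0117=0.0009$.
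\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} A. D. Ayd{\i}n, M. Iacobelli, Local crystallization in three-dimensional quantization, arXiv:2610.28547.

\bibitem{BLB} X. Blanc, C. Le Bris, Periodicity of the infinite-volume ground state of a one-dimensional quantum model, {\em Nonlinear Anal.} {\bf 48} (2002), 791--803.

\bibitem{BL} X. Blanc, M. Lewin, The crystallization conjecture: a review, {\em EMS Surv. Math. Sci.} {\bf 2} (2015), 255--306.

\bibitem{BB} J. Bourgain, H. Brezis, On the equation $\dv Y=f$ and application to control of phases, {\em J. Amer. Math. Soc.} {\bf 16} (2003), 393--426.

\bibitem{CDL} E. Canc\`es, A. Deleurence, M. Lewin, A new approach to the modeling of local defects in crystals: the reduced Hartree--Fock case, {\em Comm. Math. Phys.} {\bf 281} (2008), 129--177.

\bibitem{CBL} I. Catto, C. Le Bris, P.-L. Lions, On the thermodynamic limit for Hartree--Fock type models, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 18} (2001), 687--760.

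\bibitem{CK} H. Cohn, A. Kumar, Universally optimal distribution of points on spheres, {\em J. Amer. Math. Soc.} {\bf 20} (2007), 99--148.

\bibitem{DL} F. J. Dyson, A. Lenard, Stability of matter I, {\em J. Math. Phys.} {\bf 8} (1967), 423--434.

\bibitem{EL} W. E, J. Lu, The Kohn--Sham equation for deformed crystals, {\em Mem. Amer. Math. Soc.} {\bf 221} (2013), no. 1040.

\bibitem{FP} M. Faulhuber, P. Petersen, Uniqueness of the hexagonal lattice's universal optimality, arXiv:2611.06278.

\bibitem{FT} L. Fejes T\'oth, Lagerungen in der Ebene, auf der Kugel und im Raum, Springer, Berlin, 1953.

\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, A positive density analogue of the Lieb--Thirring inequality, {\em Duke Math. J.} {\bf 162} (2013), 435--495.

\bibitem{Fu} K. Fuchs, A quantum mechanical calculation of the elastic constants of monovalent metals, {\em Proc. Roy. Soc. London A} {\bf 153} (1936), 622--639.

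\bibitem{GLP} A. Garroni, G. Leoni, M. Ponsiglione, Gradient theory for plasticity via homogenization of discrete dislocations, {\em J. Eur. Math. Soc.} {\bf 12} (2010), 1231--1266.

\bibitem{GNY} A. Grigor'yan, Yu. Netrusov, S.-T. Yau, Eigenvalues of elliptic operators and geometric applications, {\em Surv. Differ. Geom.} {\bf 9} (2004), 147--217.

\bibitem{KL} T. Kennedy, E. H. Lieb, An itinerant electron model with crystalline or magnetic long range order, {\em Physica A} {\bf 138} (1986), 320--358.

\bibitem{KK} A. Komech, E. Kopylova, On orbital stability of ground states for finite crystals in fermionic Schr\"odinger--Poisson model, arXiv:1711.02938.

\bibitem{KKb} A. Komech, E. Kopylova, On stability of solid state in the Schr\"odinger--Poisson--Newton model, arXiv:2101.05315.

\bibitem{LS} E. H. Lieb, R. Seiringer, The Stability of Matter in Quantum Mechanics, Cambridge University Press, Cambridge, 2009.

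\bibitem{LX} S. Luo, B. Xie, On sharp stability of the BCC quantizer, arXiv:2610.26553.

\bibitem{MSZ} S. M\"uller, L. Scardia, C. I. Zeppieri, Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity, {\em Indiana Univ. Math. J.} {\bf 63} (2014), 1365--1396.

\bibitem{MN} C. B. Muratov, M. Novaga, BCC optimality for the three-dimensional Coulomb lattice energy, arXiv:2610.29732.

\bibitem{MS} C. B. Muratov, T. M. Simon, Rigidity of the Abrikosov lattice, arXiv:2612.10083.

\bibitem{OA1} OpenAI, Universal optimality of the triangular lattice, preprint, 23 September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, An atomic certificate for triangular-lattice universal optimality, preprint, 26 September 2026, github.com/openai/math.

\bibitem{PS} M. Petrache, S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture, {\em Proc. Amer. Math. Soc.} {\bf 148} (2020), 3047--3057.

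\bibitem{Ru} M. Rumin, Balanced distribution-energy inequalities and related entropy bounds, {\em Duke Math. J.} {\bf 160} (2011), 567--597.

\bibitem{Simon} B. Simon, Schr\"odinger operators in the twenty-first century, in: Mathematical Physics 2000, Imperial College Press, London, 2000, pp. 283--288.

\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, {\em Comm. Math. Phys.} {\bf 262} (2006), 209--236.

\end{thebibliography}
\end{document}
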